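# Seiberg–Witten invariants for manifolds with $b_+=1$ on each side of the wall

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The aim of this paper is to compute separately the two Seiberg–Witten invariants of a 4-manifold with $b_+=1$.

Let $X$ be a closed connected oriented smooth 4-manifold with $b_+=1$. Let $\mathfrak c$ be a class of $Spin^c(4)$-structures, with Chern class $c$ and index $w_c=\frac14(c^2-3\,\mathrm{sign}(X)-2e(X))$. The two chambers give invariants $SW^\pm(\mathfrak c)\in\Lambda^*H^1(X,\mathbb Z)$. The universal wall crossing formula of Okonek and Teleman [OT1], which extends [W], [KM] and [LL1], reads
$$SW^+(\mathfrak c)-SW^-(\mathfrak c)=\sigma(\mathfrak c),\qquad \sigma(\mathfrak c)(\lambda)=\langle\lambda\wedge\exp(-u_c),l_{o_1}\rangle. \tag{1}$$
Here $\lambda\in\Lambda^r(H_1(X,\mathbb Z)/\mathrm{Tors})$ with $r\le w_c$, and $\sigma(\mathfrak c)$ is zero in degrees above $w_c$. Furthermore $u_c(a\wedge b)=\frac12\langle a\cup b\cup c,[X]\rangle$, and $l_{o_1}$ is the orientation class of $H^1(X,\mathbb R)$.

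Let $R\subset H^1(X,\mathbb Z)$ be the radical of the rational cup product. Our main result, Theorem 12, says that **for every $X$ and every $\mathfrak c$, one of the two invariants lies in $\Lambda^{w_c}R$.** In particular
$$\big(SW^+(\mathfrak c),SW^-(\mathfrak c)\big)=(\sigma(\mathfrak c),0)\ \text{ or }\ (0,-\sigma(\mathfrak c))\qquad\text{whenever } w_c>\operatorname{rk}R. \tag{2}$$
For arbitrary $w_c$, the same alternative holds for all components of degree $r<w_c$. There is no hypothesis on $b_1$, on torsion, or on the geometry of $X$, and the bound in (2) is optimal.

If the cup product on $H^1(X,\mathbb Q)$ is non-zero, or if $b_-\le17$, we also determine which case of (2) occurs. These invariants then depend only on the cohomology ring. The number 17 is optimal too. As a further application we obtain a diagonalization theorem for $b_+=1$.

The extensions of (1) to families [LL2], [BK] and to stable cohomotopy [OT3] again compute a difference. The individual invariants were known for special classes of manifolds, such as those of positive scalar curvature and Kähler surfaces [OT1], [DKO]. For $b_+>1$, the simple type conjecture was recently proved by He, Li and Wang [HLW]. Statement (2) is its counterpart for $b_+=1$, where invariants of positive index do occur, and it includes all insertions from $H_1$.

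The proof has two parts. Section 3 combines the adjunction inequality of Ozsváth and Szabó [OS] with cyclic coverings of large prime degree. Localization modulo $p$ is a known technique; see [N], [B]. Part i) of Proposition 2 is suggested by the trace formulas of [Fr] and [Z].

Section 4 proves a quadratic relation when $b_1=0$. Circle actions on spaces of non-abelian monopoles go back to [PT] and [OT2]. The idea of attacking simple type through $SU(2)\times U(1)$-equations with two spinors is due to [HLW]. Only a summary of that paper was available to us, and we use none of its results, but those parts of Section 4 which involve neither chambers nor torsion may well have counterparts there. Our perturbations are modelled on Kronheimer's holonomy perturbations [K].

## 2. Seiberg–Witten invariants for 4-manifolds with $b_+=1$

We use the conventions of [OT1]. Fix an orientation of $H^1(X,\mathbb R)$, a component $\mathbf H_0$ of $\{\omega\in H^2(X,\mathbb R)\mid\omega^2=1\}$, and $\omega\in\mathbf H_0$. A real class $h$ is *forward* if $h^2\ge0$ and $h\cdot\omega\ge0$. It is *backward* if $-h$ is forward. Two forward classes have non-negative product.

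The invariant $SW^\pm$ is computed with a twisting class $b$ such that $\pm(c-b)\cdot\omega_g<0$. Reversing $\mathbf H_0$ interchanges the two invariants up to sign.

The space $\mathcal B^*$ of irreducible configurations has cohomology ring $\mathbb A=\mathbb Z[u]\otimes\Lambda^*H_1$, where $H_1=H_1(X,\mathbb Z)/\mathrm{Tors}$. We also regard $SW^\pm(\mathfrak c)$ as a functional on the part of $\mathbb A$ of degree $w_c$. Its value on $\lambda\in\Lambda^rH_1$ in (1) is then its value on $\lambda u^{(w_c-r)/2}$. For $b_1=0$ we write $f(\mathfrak c)$ for the integer $SW^+(\mathfrak c)$.

We need the following known facts.

**(F1) Finiteness.** For every constant $C$, only finitely many $\mathfrak c$ satisfy $SW^\pm(\mathfrak c)\neq0$ and $\pm c\cdot\omega\le C$. Indeed, a single perturbation computes all these invariants, so the usual a priori estimate applies.

**(F2) Conjugation.** If $b_1=0$, then $SW^+(\bar{\mathfrak c})=-SW^-(\mathfrak c)$ [W]. By (1), $f(\mathfrak c)+f(\bar{\mathfrak c})=1$ whenever $w_c\ge0$.

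**(F3) Blow-up** ([FS]; [OS], Theorem 3.2). If $b_1=0$, a structure of non-negative index on $X\#\overline{\mathbb P}{}^2$ has the same invariants $SW^\pm$ as the structure it induces on $X$.

**(F4) Surgery** ([OS], Proposition 2.2 and Remark 2.3). Let $X'$ be obtained by surgery on a loop representing a primitive class $l\in H_1$. Then intersection forms, $Spin^c(4)$-structures and chambers correspond. For suitable orientations, $SW^\pm_X(\mathfrak c)(\Phi\, l)=SW^\pm_{X'}(\mathfrak c)(\Phi)$.

**(F5) Adjunction** ([OS], Theorem 1.4). Let $\Sigma$ be a connected embedded surface of genus $g\ge1$ in a closed 4-manifold with $b_+\ge1$. Suppose that $[\Sigma]$ is not torsion, $\Sigma^2\ge0$, and $c\cdot\Sigma\le0$. Then the invariant of $\mathfrak c$ vanishes on all multiples of $u^g$. For $b_+=1$ this refers to $SW^+$, with $[\Sigma]$ forward.

Since $b_+=1$, fourfold products of classes in $H^1$ vanish. The products $a\cup b$ therefore span an isotropic subspace of $H^2(X,\mathbb Q)$, which has dimension at most one. If $R\ne H^1(X,\mathbb Z)$, we denote by $F\in H^2(X,\mathbb Z)/\mathrm{Tors}$ its primitive forward generator.

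## 3. Cyclic coverings

Let $a\in H^1(X,\mathbb Z)$ be primitive, and let $p$ be an odd prime not dividing the order of $\mathrm{Tors}\,H^2(X,\mathbb Z)$. Let $\pi:\tilde X\to X$ be the associated covering with group $G=\mathbb Z/p$.

Pull back $\mathfrak c$, the metric, and a regular perturbation in the chamber $+$. The resulting equations have index $pw$, where $w=w_c$. They have no reducible solutions, since $\pi^*(c-b)\cdot\pi^*\omega_g<0$. Denote their invariant by $\widetilde{SW}$.

The fixed locus of $G$ in $\tilde{\mathcal B}^*$ is $\mathcal B^*$. Indeed, an irreducible configuration has no automorphisms, so a fixed point descends to a unique configuration for some $\mathfrak c'$ with $\pi^*\mathfrak c'=\pi^*\mathfrak c$. The transfer gives $p(\mathfrak c'-\mathfrak c)=0$, hence $\mathfrak c'=\mathfrak c$.

Let $t\in H^2(BG,\mathbb F_p)$ be the standard generator.

**Lemma 1.** *Let $\Phi\in\mathbb A$ have degree $w$. Suppose that $\Theta\in H^{pw}_G(\tilde{\mathcal B}^*,\mathbb F_p)$ restricts on $\mathcal B^*$ to a unit multiple of $t^{(p-1)w/2}\Phi$, up to terms of degree $>w$ in $\mathbb A$. Then $\widetilde{SW}(\Theta)$ is a unit multiple of $SW^+(\mathfrak c)(\Phi)$ modulo $p$.*

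**Proof:** Choose a finite dimensional $G$-invariant space $V$ of perturbations which spans the cokernels along the compact moduli space of $\tilde X$. Near this moduli space, the pairs $(z,v)$ solving the equations perturbed by $v\in V$ form an oriented $G$-manifold $U$. Then $\widetilde{SW}(\Theta)=\int_U\Theta\cup v^*\mathrm{Th}(V)$, where $\mathrm{Th}$ is the Thom class.

Let $N$ be the normal bundle of $U^G$. The map $v:U^G\to V^G$ cuts out the regular moduli space $\mathcal W$ of $X$. The localization formula gives
$$\widetilde{SW}(\Theta)=\pm\int_{\mathcal W}\Theta\cup e_G(V/V^G)\,e_G(N)^{-1}.$$
The virtual bundle $N-V/V^G$ has real rank $(p-1)w$. It is the moving part of the index bundle, which is defined over the connected space $\mathcal B^*$. Hence the sign is the same on all components of $\mathcal W$. For the same reason, the quotient of Euler classes is a fixed unit times $t^{-(p-1)w/2}$, plus terms of positive degree on $\mathcal W$. The latter terms do not contribute. ∎

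**Proposition 2.** *Let $\Sigma\subset X$ be a connected oriented surface whose real class is non-zero and forward. Suppose $a|_\Sigma=0$ and $c\cdot\Sigma\le0$. Then $SW^+(\mathfrak c)$ vanishes*

*i) on $u^kl_1\cdots l_r$, if $k\ge1$ and $a(l_i)=0$ for all $i$;*

*ii) on all multiples of $y=PD(a\cup h)$, for every $h\in H^2(X,\mathbb Z)$.*

**Proof:** We may assume that $\Sigma$ has genus $g\ge1$. It lifts to $\tilde X$ with the same genus, square and Chern number, and the lift pairs positively with $\pi^*\omega$. By (F5), $\widetilde{SW}$ vanishes on multiples of $\tilde u^g$. Note that $g$ does not depend on $p$.

Fix a loop $x$ with $a(x)=1$. We construct four kinds of equivariant classes.

Push the universal line bundle on $\tilde{\mathcal B}^*\times\tilde X$ forward to a $G$-bundle of rank $p$ on $\tilde{\mathcal B}^*\times X$. On $\mathcal B^*\times X$ its equivariant Euler class is
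$$\prod_{j=0}^{p-1}(\mathbf u+jt)=\mathbf u^p-t^{p-1}\mathbf u,$$
where $\mathbf u$ is the Chern class of the universal line bundle of $X$. Slant products with a point and with $x$ give classes $\Theta_u$ and $\Theta_x$. They restrict to $u^p-t^{p-1}u$ and $-t^{p-1}x$.

Their underlying ordinary classes are $\tilde u^p$ and $\tilde u^{p-1}\tilde x$, where $\tilde x=\pi^{-1}(x)$. To see the second assertion, pull back by the degree $p$ map $\tilde x\to x$. The bundle splits, and the integral slant product becomes $p\,\tilde u^{p-1}\tilde x$.

If $a(l)=0$, the holonomies along the $p$ lifts of $l$ define a $G$-map $\tilde{\mathcal B}^*\to(S^1)^p$. Let $\Theta_l$ be the pull-back of the equivariant Thom class of $(1,\dots,1)$. It restricts to a unit times $t^{(p-1)/2}l$.

Finally, write $\pi^*a=p\tilde a$. The class $\tilde y=PD(\tilde a\cup\pi^*h)$ is $G$-invariant, and $\pi_*\tilde y=y$. Since $G$ has fixed points, $\tilde y\in H^1(\tilde{\mathcal B}^*,\mathbb Z)$ has an equivariant lift $\Theta_y$. It restricts to $y$, because $H^1(BG,\mathbb Z)=0$.

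Now let $\Phi_0=u^kl_1\cdots l_r$ with $k\geq 0$ and $a(l_i)=0$, and put $\Theta_0=\Theta_u^k\Theta_{l_1}\cdots\Theta_{l_r}$. Lemma 1 applies to each row of the following table in which $\Phi$ has degree $w$.

| $\Phi$ | $\Theta$ | underlying ordinary class |
|---|---|---|
| $\Phi_0$, with $k\ge1$ | $\Theta_0$ | divisible by $\tilde u^p$ |
| $yx\Phi_0$ | $\Theta_y\Theta_x\Theta_0$ | divisible by $\tilde u^{p-1}$ |
| $y\Phi_0$ | $t^{(p-1)/2}\Theta_y\Theta_0$ | zero |

Thus $SW^+(\mathfrak c)(\Phi)$ is divisible by every large prime, and so it vanishes. The last two rows span $y\mathbb A$. ∎

**Corollary 3.** *i) If $R\ne H^1(X,\mathbb Z)$ and $\pm c\cdot F\le0$, then $SW^\pm(\mathfrak c)\in\Lambda^{w_c}R$.*

*ii) If $R=H^1(X,\mathbb Z)$, both invariants vanish on $u^k\Lambda^rH_1$ for $k\ge1$ and $r<b_1$.*

**Proof:** i) It suffices to treat the sign $+$. For primitive $a\notin R$, choose $a'$ such that $a\cup a'$ is a positive multiple of $F$. Intersect regular fibres of maps $X\to S^1$ representing $a$ and $a'$, and join the components by a tree of tubes. The resulting surface satisfies the hypotheses of Proposition 2.

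The classes $PD(a\cup h)$ with $a\notin R$ span the annihilator $R^\perp\subset H_1\otimes\mathbb Q$. So $SW^+(\mathfrak c)$ vanishes on the ideal generated by $R^\perp$.

Choose a complement $C$ of $R^\perp$ and a primitive $a$ vanishing on $C$. Then $a\notin R$, so the invariant also vanishes on $u^k\Lambda^*C$ for $k\ge1$. Since $R$ is a direct summand of $H^1(X,\mathbb Z)$, the assertion follows.

ii) Given $l_1,\dots,l_r$, choose a primitive $a$ vanishing on them, and a hypersurface $Y$ dual to $a$. If $H^2(X,\mathbb Q)\to H^2(Y,\mathbb Q)$ is non-zero, then $Y$ contains a connected surface which is not torsion in $X$, and this surface has square zero. Otherwise some class of positive square is represented by a surface in $X\setminus Y$, which we make connected as before.

In both cases $a$ vanishes on the surface. Proposition 2, for one of the two choices of $\mathbf H_0$, shows that one invariant vanishes on $u^kl_1\cdots l_r$. Since $u_c=0$ and $r<b_1$, so does the other, by (1). ∎

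## 4. Equations with two spinors

In this section $b_1=0$ and $b_+=1$. We first define the contribution of abelian solutions to a non-abelian moduli space. The construction requires no gluing theory.

### 4.1 Tame equations

Fix a metric and a Hermitian line bundle with connection. For $\ell\ge0$, let $E_\ell$ be the Hermitian bundle of rank two with this determinant and $c_2(E_\ell)=-\ell$. Put $\mathbb T=S^1\times S^1$. A *datum* consists of:

- an oriented parameter manifold $Q$;
- two families $S_1^\pm,S_2^\pm$ over $Q$ of spinor bundles twisted by Hermitian bundles with connection, whose twisting ranks have sum $r\le3$;
- a vector bundle $K\to Q$ with a fibrewise $\mathbb T$-action, in which $(-1,-1)$ acts trivially. It is given as the sum of an oriented bundle of weight zero and complex weight bundles.

A *configuration of level $\ell$* is a triple $z=(q,A,\Psi)$ of class $L^8_1$. Here $q\in Q$, $A$ is a unitary connection on $E_\ell$ with the fixed determinant, and $\Psi=(\Psi_1,\Psi_2)$ with $\Psi_i$ a section of $S_i^+\otimes E_\ell$. We write $F_A$ for the trace-free curvature.

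Let $\mathcal G$ be the group of automorphisms of determinant one, and let $\mathbb T$ act on $(\Psi_1,\Psi_2)$ by scalars. Denote by $\mathcal B$ the set of $\mathcal G\times\mathbb T$-orbits, of all levels, with $\Psi_1\ne0$ and $\Psi_2\ne0$.

A point of $\mathcal B$ is *free* if its stabilizer is $\{\pm1\}$. Otherwise the stabilizer contains a non-central parallel automorphism. Then there is a parallel splitting $E_\ell=L_1\oplus L_2$ with $\Psi_1\in S_1^+\otimes L_1$ and $\Psi_2\in S_2^+\otimes L_j$, and the stabilizer is a circle. We call such a point *abelian of type $j$*.

For fixed $j$ and $c_1(L_1)$, these points form a Banach manifold $\mathcal F$. Since $b_1=0$, Coulomb gauge shows that $\mathcal F\simeq Q\times B\mathbb T$. Let $u_1,u_2\in H^2(\mathcal F,\mathbb Z)$ be the classes $u$ of the two spinors.

We say that $z_n\to z$ *weakly* if the following conditions hold: $q_n\to q$; the norms $\|F_{A_n}\|_{L^2}$ and $\|\Psi_n\|_{L^\infty}$ are bounded; and, after identifying the bundles outside a finite set, $(A_n,\Psi_n)\to(A,\Psi)$ locally uniformly there.

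**Definition 4.** *A tame equation is a system*
$$F_A^+=\mathfrak p_1(z),\qquad D_A\Psi=\mathfrak p_2(z),\qquad \mathfrak p_3(z)=0\in K_q,$$
*where $\mathfrak p$ is a tame map. This means that $\mathfrak p$ is $\mathcal G\times\mathbb T$-equivariant, is defined on all configurations, and satisfies:*

*a) On each level, $\mathfrak p$ is smooth from the $C^0$-topology to $L^8$.*

*b) The function $|\mathfrak p_1|+|\mathfrak p_2|/(1+|\Psi|)+|\mathfrak p_3|$ is bounded in $L^8$ when $q$ stays in a compact set and $\|\Psi\|_{L^2}$ stays bounded.*

*c) If $z_n\to z$ weakly, then $\mathfrak p(z_n)\to\mathfrak p(z)$ in $L^8$.*

*A tame function is an invariant real function with the same properties.*

**Lemma 5.** *A sequence of solutions, with $q_n$ in a compact set and $\|\Psi_n\|_{L^2}$ bounded, has a subsequence of constant level $\ell$ which converges weakly to a solution of level $\ell'\ge\ell$. If $\ell'=\ell$, it converges in $L^8_1$ modulo gauge.*

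**Proof:** By b) and the Chern–Weil formula, the levels and the norms $\|F_A\|_{L^2}$ are bounded.

Put $\varphi=(1+|\Psi|^2)^{1/2}$. Testing the Weitzenböck formula against $\varphi^{2s-2}\Psi$ gives
$$\|\nabla\varphi^s\|_{L^2}\le Cs^2\|h\varphi^s\|_{L^2}\le C's^2\|\varphi^s\|_{L^{8/3}}\qquad(s\ge1),$$
where $h$ is bounded in $L^8$ by b). Since $L^2_1\subset L^4$, Moser iteration bounds $\|\Psi\|_{L^\infty}$.

The rest is Uhlenbeck's argument ([U1]; [DK], §4.4; see [K] for perturbed equations). Away from the finitely many points where curvature concentrates, Coulomb gauges and elliptic estimates bound $(A,\Psi)$ in $L^8_{1,\mathrm{loc}}$. So a subsequence converges there, weakly in $L^8_{1,\mathrm{loc}}$ and locally uniformly.

The limit connection has finite energy, so it extends in $L^2_1$ across these points [U2]. As $F_A^+$ and $D_A\Psi$ lie in $L^8$ and $\Psi$ is bounded, the extended pair is of class $L^8_1$ in Coulomb gauge. It is a solution by c).

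Since $F^+_{A_n}$ is bounded in $L^8$, only anti-selfdual energy can concentrate. Hence every concentration point raises the level. If there is none, c) and the elliptic estimate give strong convergence. ∎

**Lemma 6.** *i) Countably many tame functions separate the points of $\mathcal B$.*

*ii) At a point of $\mathcal B$, every element of the target space fixed by the stabilizer is the value of a tame map. Locally on $\mathcal F$, this map can be chosen to depend smoothly on the point and the value.*

*iii) The differentials of tame functions separate the tangent vectors of $\mathcal F$.*

**Proof:** Let $P_A(x,y)$ be parallel transport from $y$ to $x$ along the shortest geodesic. For almost every pair $(x,y)$, this geodesic is unique and misses a given finite set. The integrals below therefore satisfy a)–c), by dominated convergence. We trivialize the families locally over $Q$ and suppress cut-off functions on $Q$.

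Fix $z$ with $\Psi_1\ne0$, on a bundle $E$. For any configuration $z'$ on a bundle $E'$, put
$$\iota(x)=\frac2{\|\Psi_1\|^2}\int_XP_{A'}(x,y)\,[\Psi_1'(y)\Psi_1(y)^*]\,P_A(x,y)^{-1}dy.$$
The bracket contracts the spinor indices and projects $\mathrm{Hom}(E,E')$ orthogonally onto the real multiples of isometries of determinant one. If $z'=gz$ with $g\in\mathcal G$, then $\iota=g$. Define
$$\rho_z(z')=|q'-q|^2+\|\iota^*\Psi'-\Psi\|_{L^2}^2+\iint|\iota(x)^*P_{A'}(x,y)\iota(y)-P_A(x,y)|^2 .$$

If $\rho_z(z')=0$, then $\iota$ is almost everywhere an isometry which intertwines the parallel transports. It therefore agrees with a continuous isomorphism, which carries $z$ to $z'$. Thus $\rho_z$ vanishes exactly on the $\mathcal G$-orbit of $z$.

i) The function $\rho_z$ depends continuously on $z$. So the $\rho_z$, for $z$ in a countable dense set, separate $\mathcal G$-orbits. The $\mathbb T$-averages of rational polynomials in these functions separate the points of $\mathcal B$.

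ii) Transport the prescribed value $\zeta$ from $z$ to $z'$ by $\iota$, multiply by a cut-off function of $\rho_z(z')/\varepsilon$, and average over $\mathbb T$. The result is tame and linear in $\zeta$. After normalization, its value at $z$ defines an operator on the stabilizer-invariant vectors. This operator tends to the identity in norm as $\varepsilon\to0$. It is thus invertible for small $\varepsilon$, and remains so at nearby points of $\mathcal F$.

iii) Use functions on $Q$, together with the integrals of
$$\langle P_A(x_0,x_1)P_A(x_1,x_2)P_A(x_2,x_3)\Psi_i(x_3),\Psi_i(x_0)\rangle_E$$
against smooth kernels. Suppose that all their differentials vanish on a tangent vector $(\dot q,\alpha,\phi_1,\phi_2)$. Then $\dot q=0$, and the displayed expression has derivative zero almost everywhere.

Where $\Psi_1(x_0)$ and $\Psi_1(x_3)$ are non-zero, the integral of $\alpha$ along the broken geodesic is then independent of $x_1,x_2$. So $\alpha$ is exact, and we may assume $\alpha=0$. Now $\phi_i(x)\otimes\bar\Psi_i(y)+\Psi_i(x)\otimes\bar\phi_i(y)=0$. This gives $\phi_i\in i\mathbb R\Psi_i$, so the tangent vector is zero in $\mathcal F$. ∎

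By Lemma 5 and Lemma 6 i), weak convergence makes the space of solutions in $\mathcal B$ locally compact and metrizable. By the Stone–Weierstrass theorem, tame functions approximate continuous functions on its compact subsets.

The abelian solutions form a closed subset, which meets locally only finitely many strata $\mathcal F$. Indeed, for abelian connections the curvature bounds leave finitely many Chern classes and exclude concentration.

Let $d$ be the index of the equation on level zero, modulo $\mathcal G\times\mathbb T$. On level $\ell$ the index is
$$d-(8-2r)\ell\le d-2\ell.$$
We orient level zero using Donaldson's orientation [D], the complex structures, and the orientations of $Q$, $K$ and $\mathbb T$.

**Counting free solutions.** Suppose $d=0$, and let $Z$ be a compact open set of solutions, all free. Isolate $Z$ by finitely many inequalities between tame functions. By Lemma 5, under small tame perturbations the solutions in this neighbourhood stay free and stay away from its boundary.

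The solutions of the largest occurring level are compact in $L^8_1$. If this level is positive, its index is negative, so Lemma 6 ii) and Sard's theorem remove them. They do not reappear under further small perturbations. After finitely many steps only level zero remains. We make it regular and count it with signs.

The same procedure applies to one-parameter families, since the positive levels still have negative index. Hence the count is well defined, and it is invariant under homotopies and bordisms which preserve compactness and freeness. If only level zero occurs, it is the usual Euler number of a Fredholm section.

**Local numbers.** Now suppose $d=1$, and let $Z$ be a compact open subset of the set of abelian solutions. Choose a compact neighbourhood $U$ of $Z$ in the solution space which contains no other abelian point. Choose a tame function $h$ which is negative on $Z$ and positive on the boundary of $U$.

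The *local number* $I(Z)$ is the count of solutions in $U$ after adding the equation $h=0$. By interpolation, it does not depend on $h$ or $U$. It is additive in $Z$ and invariant under deformation. If the whole solution space is compact, we may take $U$ to be all of it and $h=-1$. Writing $Z_{\mathcal F}$ for the solutions in $\mathcal F$, we then obtain
$$\sum_{\mathcal F}I(Z_{\mathcal F})=0. \tag{3}$$

### 4.2 Contributions of abelian solutions

Assume $d=1$. On $\mathcal F$, the equation takes values in the part of the target fixed by the stabilizer. It is an oriented Fredholm section of some index $m$. A compact open set $Z$ of its zeros therefore has a virtual class $[Z]\in H_m(\mathcal F)$.

**Proposition 7.** *There is a linear map $J:H_m(\mathcal F,\mathbb Q)\to\mathbb Q$, depending only on the datum and on $\mathcal F$, such that $I(Z)=J[Z]$ for every tame equation.*

**Proof:** Let $\phi:M\to\mathcal F$ be a smooth map from a closed oriented $m$-manifold. Using Lemma 6 and partitions of unity on $M$, choose:

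1. a smooth family of tame equations $\mathfrak e_p=0$, $p\in M$, with $\mathfrak e_p(\phi(p))=0$;
2. a finite dimensional oriented space $V$ of tame maps such that $\mathfrak e_p(z)+v(z)$, restricted to $\mathcal F\times V$, has surjective differential at $(\phi(p),0)$, so that the kernels form an oriented bundle $\mathcal K\to M$;
3. a smooth family of maps $g_p(z,v)\in\mathcal K_p$ with tame components, which vanish at $(\phi(p),0)$ and whose differentials there restrict to the identity of $\mathcal K_p$.

The system
$$\mathfrak e_p(z)+v(z)=0,\qquad g_p(z,v)=0 \tag{4}$$
is a tame equation of index one, with parameter space $Q\times M\times V$ and bundle $K\oplus\mathcal K$. The graph of $\phi$ is a compact open set of its abelian solutions, and it is regular as such. Let $J(M,\phi)$ be its local number.

This number does not change if we enlarge $V$ to $V\oplus V'$ and append the equation $v'=0$. Up to such an enlargement, choices made on the boundary of a bordism extend over the bordism, because conditions 1 and 3 are convex. So $J$ is a well-defined homomorphism on the oriented bordism group $\Omega_m(\mathcal F)$.

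Suppose that $M=M_0\times M'$ with $\dim M_0>0$, and that $\phi$ factors through $M'$. Make all choices over $M'$. With the equation $h=0$ added, the system over $M'$ has negative index, so its solutions can be removed. Hence $J(M,\phi)=0$. Such products span the kernel of the surjection $\Omega_m(\mathcal F)\otimes\mathbb Q\to H_m(\mathcal F,\mathbb Q)$. Thus $J$ descends to rational homology.

Finally, let $\mathfrak e$ and $Z$ be given. After a small perturbation, $Z$ is regular in $\mathcal F$. Take $M=Z$, $\mathfrak e_p=\mathfrak e$ and $V=0$, so that $\mathcal K=TZ$. Choose a map $g$ to Euclidean space, with tame components, which embeds $Z$. Let $g_p(z)$ be the orthogonal projection of $g(z)-g(p)$ to $T_pZ$.

Near the diagonal, the equation $g_p(z)=0$ determines $p$ uniquely and non-degenerately as a function of $z$. Hence $J[Z]=I(Z)$ up to a universal sign, which we absorb into $J$. ∎

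**Lemma 8.** *Suppose that $Q$ is a point and that the weights of $K$ are among $1,\ t_1t_2,\ t_1t_2^{-1}$. If $\mathcal F$ has type 2, level zero and $m=0$, then $J[\mathrm{pt}]=\pm1$. The sign is unchanged when $c_1(L_1)$ changes by torsion.*

**Proof:** By Lemma 5, all solutions near a point of $\mathcal F$ have level zero, so an ordinary Kuranishi model applies. The stabilizer modulo $\{\pm1\}$ acts with weights $\pm1$ on the normal deformations and obstructions.

Conjugate the negative weight spaces. The model at a regular abelian solution is then a map $\mathbb C^{k+1}\to\mathbb C^k$, equivariant for scalar multiplication by $S^1$. Its local number is $\pm\langle c_1(\mathcal O(1))^k,[\mathbb P^k]\rangle=\pm1$.

The conjugations contribute signs determined by indices. Donaldson's orientation differs from the complex orientation at $L_1\oplus L_2$ by a sign which depends only on the real class of $c_1(L_1)-c_1(L_2)$ ([D], Proposition 3.25). ∎

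To treat torsion in $H^2(X,\mathbb Z)$, we must compare the maps $J$ of different data.

**Lemma 9.** *Let $\tau$ be a line bundle of finite order on $X$. For every $N$ there is a $k>0$ such that $H=\mathcal O(k)$ satisfies $\tau\oplus H\cong\mathbb C\oplus(\tau\otimes H)$ on $X\times\mathbb P^N$.*

**Proof:** It suffices to find a nowhere vanishing section of $\tau\oplus H$. There is one over $X\times\mathrm{pt}$. The obstructions to extending it lie in $H^{i+1}(X\times\mathbb P^N,X\times\mathrm{pt};\pi_iS^3)$. They are torsion: the first is $c_1(\tau)c_1(H)$, and the others have finite coefficient groups.

A cellular self-map of $\mathbb P^N$ which multiplies $H^2$ by $k'$ multiplies the Künneth summands of these groups by positive powers of $k'$. Pulling back by such maps kills the finitely many obstructions one after another. ∎

**Proposition 10.** *Let $Q$ be a point, let both twisting ranks be one, and let $\mathcal F$ have type 2. Then $J:H_m(B\mathbb T,\mathbb Q)\to\mathbb Q$ does not change when $S_1$ or $S_2$ is tensored with a line bundle $\tau$ of finite order.*

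**Proof:** We treat $S_1$; the argument for $S_2$ is the same. Given $M\to B\mathbb T$, form the systems (4) for $S_1$ and for $S_1\otimes\tau$. Let $I$ and $I'$ be their local numbers.

Over $\mathcal F$, the index bundle of the $i$-th abelian Dirac operator is a multiple of the line bundle with Chern class $u_i$. The multiplicity depends only on real classes. The two bundles $\mathcal K$ are therefore stably isomorphic. After enlarging $V$, we may assume that the two systems have the same parameter space and the same oriented bundle $K\oplus\mathcal K$.

Multiply the parameter space by $\mathbb P^N$ and put $H=\mathcal O(k)$, with $N$ and $k$ to be chosen. Introduce a third spinor $\Phi$. In the first system it is a section of $S_1^+\otimes\tau\otimes H\otimes E_\ell$, and in the second a section of $S_1^+\otimes H\otimes E_\ell$. We regard $(\Psi_1,\Phi)$ as the first spinor of a datum with $r=3$.

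Add the equations
$$D_A\Phi=0,\qquad\iint \gamma_{i\alpha}(x,y)\cdot\langle\Phi(x),P_A(x,y)\Psi_i(y)\rangle_E=0\qquad(i=1,2;\ 1\le\alpha\le a), \tag{5}$$
with smooth kernels $\gamma_{i\alpha}$. The integrals take values in $H$ and have weight $t_1t_i^{-1}$.

At an abelian point of type 2, the integrals with index $i$, taken over all kernels, determine the $L_i$-component of $\Phi$. Since $M$ is compact, finitely many kernels make the linear system (5) injective along $M$. We use the same large number $a$ of kernels for both systems. By Lemma 5, applied with $\|\Phi\|_{L^2}=1$, injectivity persists at all nearby solutions of (4), of any level, also after small perturbations.

Let $N\ge0$ be minus the complex index of (5) on level zero. It is the same for both systems, and with this choice the enlarged systems have index one. Choose $k$ as in Lemma 9.

We compute the local numbers of $M\times\mathbb P^N$ in two ways. First, perturb (4), with $h=0$ added, so that it has only regular solutions of level zero. Each of these gives a copy of $\mathbb P^N$ in the enlarged system, with obstruction bundle $H^{\oplus N}$. So the local numbers are $k^NI$ and $k^NI'$.

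On the other hand, Lemma 9 identifies the two enlarged data, up to a change of connection, which is a tame map. In both systems the abelian locus $M\times\mathbb P^N$ has an obstruction bundle of the form $O\otimes H$. Here $O$ has rank $a-\delta$ and total Chern class $(1+u_1)^{-\delta}$, where $\delta$ is the common Dirac index of $S_1\otimes L_1$ and $S_1\otimes\tau\otimes L_1$. The two virtual classes therefore agree, and Proposition 7 gives $k^NI=k^NI'$. ∎

### 4.3 A quadratic relation

Let $c_1,c_2$ be real Chern classes of $Spin^c(4)$-structures. Suppose that their indices are non-negative, with sum $2W>0$. For $\eta\in H^2(X,\mathbb Z)$ put
$$\Delta(\eta)=w_{c_1+2\eta}+w_{c_2-2\eta}-2W=\eta\cdot(c_1-c_2)+2\eta^2.$$

**Proposition 11.** *There are rational numbers $C(\eta)$ such that*
$$\sum_\eta C(\eta)\,f(\mathfrak c_1+\eta)\,f(\mathfrak c_2-\eta)=0 \tag{6}$$
*for all $\mathfrak c_1,\mathfrak c_2$ with real classes $c_1,c_2$, and such that:*

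*i) $C(\eta)=0$ if $\Delta(\eta)<0$, or if $\Delta(\eta)=0$ and $\eta^2<0$;*

*ii) $C(\eta)=C(0)\neq0$ if $\eta$ is torsion.*

The sum is finite by (F1).

**Proof:** We work on $\hat X=X\#\overline{\mathbb P}{}^2$, with exceptional class $e$. Let $\hat{\mathfrak c}_i$ be the extension of $\mathfrak c_i$ with real class $c_i+e$, and write $\hat\eta=\eta+ke$. Choose $n$ so large that
$$SW^-(\hat{\mathfrak c}_1+\hat\eta)\,SW^+(\hat{\mathfrak c}_2+ne+\hat\eta)=0\quad\text{for all }\hat\eta \tag{7}$$
and for all of the finitely many choices of $\mathfrak c_1,\mathfrak c_2$. This is possible: by (F3) and (F1), a non-zero product confines $\eta$ to a finite set independent of $n$. Non-negativity of the two indices then bounds both $|k|$ and $|n+k|$.

*The equations.* Let $Q$ be a point, and let $c_1(E_\ell)=ne$. Let $S_1,S_2$ be the spinor bundles of $\hat{\mathfrak c}_1-ne$ and $\hat{\mathfrak c}_2$.

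Denote by $\mu(\Psi_i)$ the component of $\Psi_i\Psi_i^*$ which is trace-free in both tensor factors. Put
$$\mu(\Psi)=\mu(\Psi_1)+\mu(\Psi_2),\qquad \nu(\Psi_2)=(\mathrm{Tr}_E\,\Psi_2\Psi_2^*)_0,\qquad\varrho=(1+\kappa|\Psi|^2)^{-1}.$$
Normalize Clifford multiplication $\Gamma$ so that a twisting curvature $F$ enters the Weitzenböck formula as $\Gamma(F^+)$. Put $\Omega=\Gamma(i\omega_g)$, where $\omega_g$ is the forward selfdual harmonic form of norm one.

For small $s,\kappa>0$ and an imaginary coclosed 1-form $\beta$, consider
$$\begin{aligned}D_A\Psi_1&=0,&\qquad\Gamma(F_A^+)&=\varrho\,\mu(\Psi),\\ D_{A+\beta}\Psi_2&=0,&\Gamma(d^+\beta)+\Omega&=s\varrho\,\nu(\Psi_2).\end{aligned} \tag{8}$$
The last equation determines $\beta$ as a function of $\Psi$, bounded in $C^0$. It leaves one real equation,
$$s\int\langle\varrho\,\nu(\Psi_2),\Omega\rangle=\|\Omega\|^2. \tag{9}$$

Thus (8) is tame. We take
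$$K=\mathbb R\oplus(t_1t_2)^{\oplus W}\oplus(t_1t_2^{-1})^{\oplus(W-1)},$$
with (9) in the first summand and the zero map in the others. On level zero, the anti-selfduality complex has index $2n^2-6$, and the Dirac operators have total real index $4W+8-2n^2$. Therefore
$$d=(4W+2)-\dim\mathbb T-\operatorname{rk}K=1.$$

*Compactness.* At a point of $\hat X$, write $\Psi_i=x\,e_1\otimes e_1'+y\,e_2\otimes e_2'$ in orthonormal bases, with $x,y\ge0$. As a $3\times3$ matrix in the Pauli bases, $\mu(\Psi_i)$ is a positive multiple of $\mathrm{diag}(2xy,-2xy,x^2+y^2)$. Hence $\det\mu(\Psi_i)\le0$, and $|\mu(\Psi_i)|^2\ge\theta|\Psi_i|^4$ for a constant $\theta>0$.

If $\nu(\Psi_2)=0$ and $\Psi_2\ne0$, then $x=y$ for $\Psi_2$, so $\det\mu(\Psi_2)<0$. This excludes $\mu(\Psi_1)=-\mu(\Psi_2)$. By homogeneity, there is a constant $0<\theta_s\le\theta$ with
$$|\mu(\Psi)|^2+s|\nu(\Psi_2)|^2\ge\theta_s|\Psi|^4.$$

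Solutions of (8) are smooth in a suitable gauge. At a maximum of $|\Psi|$, the Weitzenböck formula gives
$$\varrho\,\big(|\mu(\Psi)|^2+s|\nu(\Psi_2)|^2\big)\le C|\Psi|^2,$$
with $C$ independent of $s$, $\kappa$ and the level. Take $\kappa\le\theta_s/2C$. Then $|\Psi|^2\le2C/\theta_s$.

If $\Psi_1=0$, the same argument gives $|\Psi|^2\le2C/\theta$, which contradicts (9) for small $s$. Equation (9) also excludes $\Psi_2=0$. By Lemma 5 the solution space in $\mathcal B$ is compact, so (3) holds.

*Abelian solutions.* Write $c_1(L_1)=ne+\hat\eta$ and $c_1(L_2)=-\hat\eta$, and put $\xi=ne+2\hat\eta$. The level is $\hat\eta^2+n\,e\cdot\hat\eta$. The spinor $\Psi_1$ belongs to $\hat{\mathfrak c}_1+\hat\eta$. The spinor $\Psi_2$ belongs to $\hat{\mathfrak c}_2-\hat\eta$ in type 2, and to $\hat{\mathfrak c}_2+ne+\hat\eta$ in type 1.

Let $\alpha_1,\alpha_2$ be the two connection forms, measured from suitable reference connections, and put $\nu_i=(\Psi_i\Psi_i^*)_0$. With upper signs for type 2, the curvature equations become
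$$\Gamma(d^+\alpha_i)=\sum_jG_{ij}(\varrho\nu_j-r_j\Omega),\qquad G=\frac12\begin{pmatrix}1&\mp1\\\mp1&1+2s\end{pmatrix},$$
where
$$r_1=\pm\frac1s-2\pi\,\xi\cdot\omega_g,\qquad r_2=\frac1s.$$
Choose $s$ so that $r_1\ne0$ for every $\hat\eta$.

The matrix $G$ is positive definite. Deform first $\kappa$ to zero, and then $G$ to the identity. The maximum principle gives compactness throughout. Neither spinor can vanish identically, since the harmonic part of $\varrho\nu_i$ is always $r_i\Omega\ne0$. We arrive at a product $\mathcal W_1\times\mathcal W_2$ of Seiberg–Witten moduli spaces, in the chambers given by the signs of $r_1$ and $r_2$.

Suppose that $r_1<0$ in type 2, or $r_1>0$ in type 1. For small $s$, the Chern class of the second structure then has very negative product with $\omega_g$. Its invariant $SW^+$ vanishes by (F1). In the remaining cases of type 1, the virtual class vanishes by (7).

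So only type 2 contributes to (3), with both invariants taken in the chamber $+$. In type 2 the summand $(t_1t_2)^{\oplus W}$ of $K$ is fixed by the stabilizer. The virtual class is therefore
$$\pm f(\hat{\mathfrak c}_1+\hat\eta)\,f(\hat{\mathfrak c}_2-\hat\eta)\;(u_1+u_2)^W\cap[\mathbb P^{k_1}\times\mathbb P^{k_2}],$$
where $2k_1,2k_2$ are the two indices, and the sign depends only on real classes. Its dimension is $m=\Delta(\eta)-2k^2$.

*The coefficients.* If $k_1$, $k_2$, $m$ and the level are all non-negative, put
$$\hat C(\hat\eta)=\pm J\big((u_1+u_2)^W\cap[\mathbb P^{k_1}\times\mathbb P^{k_2}]\big),$$
with the same sign. Otherwise put $\hat C(\hat\eta)=0$. Let $C(\eta)=\sum_k\hat C(\eta+ke)$.

By Proposition 10, these numbers do not depend on the choice of $\mathfrak c_1,\mathfrak c_2$. Formula (3), Proposition 7 and (F3) now give (6).

If $\Delta(\eta)<0$, then $m<0$ for all $k$. If $\Delta(\eta)=0$, only $k=0$ occurs, and its level is $\eta^2$. This proves i). For torsion $\eta$, Lemma 8 gives $C(\eta)=\pm\binom W{k_1}$ with a sign independent of $\eta$. This proves ii). ∎

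## 5. The invariants on each side of the wall

**Theorem 12.** *Let $X$ be a closed connected oriented smooth 4-manifold with $b_+=1$. For every $\mathfrak c$ there is a sign $\varepsilon$, depending only on the real class of $c$, such that*
$$SW^\varepsilon(\mathfrak c)\in\Lambda^{w_c}R,\qquad SW^{-\varepsilon}(\mathfrak c)=SW^\varepsilon(\mathfrak c)-\varepsilon\,\sigma(\mathfrak c).$$
*If $R\neq H^1(X,\mathbb Z)$, any sign with $\varepsilon\,c\cdot F\le0$ has this property. If $c^2\ge0$, any sign with $\varepsilon\,c\cdot\omega\le0$ has this property.*

We first treat the case $b_1=0$.

**Proposition 13.** *Suppose $b_1=0$ and $w_c>0$. Then $f(\mathfrak c)\in\{0,1\}$, and this value depends only on the real class of $c$. It is $0$ if $c$ is backward, and $1$ if $c$ is forward.*

**Proof:** Identify the set of $Spin^c(4)$-structures with $H^2(X,\mathbb Z)$ by choosing a base point. Let $\chi$ be a unitary character of this group. For a real class $c$, put $f_\chi(c)=\sum\chi(\mathfrak c)f(\mathfrak c)$, summed over the structures with real class $c$.

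Multiply (6) by $\chi(\mathfrak c_1)\chi(\mathfrak c_2)=\chi(\mathfrak c_1+\eta)\chi(\mathfrak c_2-\eta)$ and sum over $\mathfrak c_1,\mathfrak c_2$. This gives
$$\sum_\eta C(\eta)\,f_\chi(c_1+2\eta)\,f_\chi(c_2-2\eta)=0. \tag{10}$$

Let $\mathcal P$ be the set of pairs $(c_1,c_2)$ such that $f_\chi(c_1)f_\chi(c_2)\ne0$ and $c_1+c_2$ is backward. It is finite by (F1). We claim that $w_{c_1}+w_{c_2}=0$ on $\mathcal P$.

Suppose not. Among the pairs in $\mathcal P$ with maximal $w_{c_1}+w_{c_2}$, choose one with minimal $(c_1+c_2)\cdot\omega$. By Proposition 11 ii), the torsion classes $\eta$ make a non-zero total contribution to (10). So the term of some non-torsion $\eta$ is non-zero.

The pair $(c_1+2\eta,c_2-2\eta)$ then lies in $\mathcal P$, so $\Delta(\eta)\le0$ by maximality. By Proposition 11 i), $\Delta(\eta)=0$ and $\eta^2\ge0$. Interchanging $c_1$ and $c_2$ and replacing $\eta$ by $-\eta$ if necessary, we may assume that $\eta$ is backward.

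Then $(c_1+2\eta,c_2)$ also lies in $\mathcal P$, and
$$w_{c_1+2\eta}-w_{c_1}=\tfrac12\big(\Delta(\eta)+\eta\cdot(c_1+c_2)\big)\ge0.$$
Since $\eta\cdot\omega<0$, this contradicts our choice. The claim follows.

Now let $w_c>0$. The claim, applied to $(c,-c)$, gives $f_\chi(c)f_\chi(-c)=0$. If $\chi$ is non-trivial on the torsion subgroup, (F2) gives $|f_\chi(-c)|=|f_\chi(c)|$, so both vanish. By Fourier inversion, $f$ is constant on the structures with real class $c$.

For $\chi=1$ we now obtain $f(\mathfrak c)(1-f(\mathfrak c))=0$. If $c$ is backward, the claim applied to $(c,c)$ gives $f(\mathfrak c)=0$. The forward case follows from (F2). ∎

**Proof of Theorem 12:** The second formula is (1), so only the first needs proof. If $R\ne H^1(X,\mathbb Z)$, it is Corollary 3 i); note that a backward class $c$ satisfies $c\cdot F\le0$.

Let $R=H^1(X,\mathbb Z)$. If $w_c\le b_1$, then Corollary 3 ii) shows that both invariants lie in $\Lambda^{w_c}R$.

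If $w_c>b_1$, the same corollary shows that both invariants are multiples of $l_{o_1}$. Perform surgery on loops representing a basis of $H_1$. By (F4), the two coefficients are the invariants of a structure of index $w_c-b_1>0$ on a manifold with $b_1=0$. Proposition 13 completes the proof. ∎

## 6. Applications and examples

**Corollary 14.** *Suppose that $R\ne H^1(X,\mathbb Z)$ or that $b_-\le17$. Then both invariants of every $\mathfrak c$ with $w_c>\operatorname{rk}R$ are determined by the cohomology ring, the class $c$ and the orientation data.*

**Proof:** In the first case the sign $\varepsilon$ is determined by $c\cdot F$. Otherwise $R=H^1(X,\mathbb Z)$, and we have $w_c=2\delta_c+b_1-2$ with $\delta_c=\frac18(c^2-\mathrm{sign}(X))$. So $w_c>b_1$ gives $\delta_c\ge2$, that is, $c^2\ge17-b_-\ge0$. The sign is then determined by $c\cdot\omega$. ∎

**Corollary 15.** *Let $X$ be a closed connected oriented smooth 4-manifold with $b_+=1$ and non-zero cup product on $H^1(X,\mathbb Q)$. Then the negative definite unimodular lattice $F^\perp/\mathbb ZF$ is diagonalizable.*

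**Proof:** Every characteristic vector of $F^\perp/\mathbb ZF$ lifts to a characteristic class $c$ with $c\cdot F=0$ and the same square. Both signs are then allowed in Theorem 12, so $\sigma(\mathfrak c)\in\Lambda^*R$.

If $w_c\ge b_1$, the component of $\sigma(\mathfrak c)$ of degree $b_1$ would be $l_{o_1}$, which does not lie in $\Lambda^*R$. Hence $w_c<b_1$, so $\delta_c\le0$. This means $-c^2\ge\operatorname{rk}(F^\perp/\mathbb ZF)$. By Elkies' theorem [E], a definite unimodular lattice whose characteristic vectors all have norm at least its rank is diagonalizable. ∎

**Example:** The bound $w_c>\operatorname{rk}R$ in (2) is optimal. Let $Y$ be zero surgery on a twist knot with Alexander polynomial $mt+(1-2m)+mt^{-1}$. On $S^1\times Y$, the class $c=0$ has index zero, and both invariants have absolute value $|m|$ [MT], [OT4].

On $X=(S^1\times Y)\#k(S^1\times S^3)$, the class $c=0$ has $w_c=k=\operatorname{rk}R$. By (F4), both invariants are $\pm m$ times a generator of $\Lambda^kR$. The cohomology ring of $X$ does not depend on $m$.

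**Example:** The bound $b_-\le17$ in Corollary 14 is optimal. On $\mathbb P^2\#18\overline{\mathbb P}{}^2$, the characteristic class $c=5h+3e_1+e_2+\dots+e_{18}$ has $c^2=-1$ and $w_c=2$. Reflection in $c$ is an automorphism of the cohomology ring which preserves $\mathbf H_0$ and sends $c$ to $-c$. By (F2), however, $SW^+(c)\ne SW^+(-c)$.

## References

[B] Baraglia, D.: *Equivariant Seiberg–Witten theory*, arXiv:2406.00642.

[BK] Baraglia, D.; Konno, H.: *On the Bauer–Furuta and Seiberg–Witten invariants of families of 4-manifolds*, J. Topol. 15, 2022.

[D] Donaldson, S.: *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26, 1987.

[DK] Donaldson, S.; Kronheimer, P.: *The geometry of four-manifolds*, Oxford, 1990.

[DKO] Dürr, M.; Kabanov, A.; Okonek, Ch.: *Poincaré invariants*, Topology 46, 2007.

[E] Elkies, N.: *A characterization of the $\mathbb Z^n$ lattice*, Math. Res. Lett. 2, 1995.

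[FS] Fintushel, R.; Stern, R.: *Immersed spheres in 4-manifolds and the immersed Thom conjecture*, Turkish J. Math. 19, 1995.

[Fr] Frøyshov, K.: *Monopole Floer homology for rational homology 3-spheres*, arXiv:0809.4842.

[HLW] He, S.; Li, Z.; Wang, J.: *The Seiberg–Witten simple type conjecture*, arXiv:2612.19395.

[K] Kronheimer, P.: *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70, 2005.

[KM] Kronheimer, P.; Mrowka, T.: *The genus of embedded surfaces in the projective plane*, Math. Res. Lett. 1, 1994.

[LL1] Li, T.-J.; Liu, A.: *General wall crossing formula*, Math. Res. Lett. 2, 1995.

[LL2] Li, T.-J.; Liu, A.: *Family Seiberg–Witten invariants and wall crossing formulas*, Comm. Anal. Geom. 9, 2001.

[MT] Meng, G.; Taubes, C.: *SW = Milnor torsion*, Math. Res. Lett. 3, 1996.

[N] Nakamura, N.: *Mod $p$ equality theorem for Seiberg–Witten invariants under $\mathbb Z_p$-actions*, arXiv:0905.3022.

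[OS] Ozsváth, P.; Szabó, Z.: *Higher type adjunction inequalities in Seiberg–Witten theory*, J. Differential Geom. 55, 2000; numbering as in arXiv:math/0005268.

[OT1] Okonek, Ch.; Teleman, A.: *Seiberg–Witten invariants for manifolds with $b_+=1$, and the universal wall crossing formula*, Int. J. Math. 7, 1996.

[OT2] Okonek, Ch.; Teleman, A.: *Quaternionic monopoles*, Comm. Math. Phys. 180, 1996.

[OT3] Okonek, Ch.; Teleman, A.: *Cohomotopy invariants and the universal cohomotopy invariant jump formula*, J. Math. Sci. Univ. Tokyo 15, 2008.

[OT4] Okonek, Ch.; Teleman, A.: *3-dimensional Seiberg–Witten invariants and non-Kählerian geometry*, Math. Ann. 312, 1998.

[PT] Pidstrigach, V.; Tyurin, A.: *Localisation of the Donaldson's invariants along Seiberg–Witten classes*, arXiv:dg-ga/9507004.

[U1] Uhlenbeck, K.: *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83, 1982.

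[U2] Uhlenbeck, K.: *The Chern classes of Sobolev connections*, Comm. Math. Phys. 101, 1985.

[W] Witten, E.: *Monopoles and four-manifolds*, Math. Res. Lett. 1, 1994.

[Z] Zemke, I.: *Duality and mapping tori in Heegaard Floer homology*, arXiv:1801.09270.
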